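\documentclass[11pt,a4paper]{article}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{mathpazo,microtype}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\title{\bfseries A Lichnerowicz estimate and uniformization for the singular $Q$-curvature equation on spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We solve the problem of constant positive $Q$-curvature on $S^n$,
$n\ge3$, with conical orders between minus one and zero. With three or
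more cone points a metric exists exactly when Troyanov's inequalities
hold, and it is then unique and nondegenerate. This extends the theorem
of Luo and Tian from surfaces to every dimension. The cones may be
replaced by an arbitrary positive measure. The main step is a sharp
Lichnerowicz estimate for the critical GJMS operator: a conformal metric
on $S^n$ with $Q\ge(n-1)!$ has first positive eigenvalue at least $n!$.
We deduce Beckner's inequality, with the round constant, for all such
metrics, and a volume comparison of Bishop type. On the round
four-sphere with constant coefficient, the results decide the singular
Paneitz equation at every mass up to the geometric one, including the
resonant mass.
\end{abstract}

\tableofcontents

\section{The equation, the uniformization theorem and the spectral gap}
For the singular Paneitz equation with orders in $(-1,0)$, Ahmedou, Wu
and Zhang compute the Leray--Schauder degree in the chambers
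\cite{AWZBlowup} and on the resonant walls \cite{AWZMorse}. A degree
does not count solutions, and a vanishing degree does not exclude them.
The basic geometric case is constant $Q$-curvature on the round sphere
with prescribed cones. There the degree is one below the first wall and
zero above it. We prove that these are the actual numbers of solutions,
and we decide the wall itself. The argument works in every dimension
$n\ge3$ and needs no blow-up analysis. It shows instead that every
solution is a global minimizer.

\subsection{The singular equation}
Let $n\ge3$, let $g_0$ be the round metric on $S^n\subset\R^{n+1}$, and
let $\sigma$ be its volume measure normalized to mass one. We identify
a function with the measure having that density with respect to
$\sigma$. The critical GJMS operator $P$ of $g_0$ acts on spherical
harmonics of degree $l$ as multiplication by $l(l+1)\cdots(l+n-1)$.
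For $n=4$ it is the Paneitz operator. A metric $g=e^{2u}g_0$ has
\[
 P_g=e^{-nu}P,\qquad Q_g=e^{-nu}\big(Pu+(n-1)!\big).
\]
Thus the round sphere has $Q=(n-1)!$. For $n=4$ this is twice the
normalization of \cite{AWZMorse}.

Let $\nu\ge0$ be a finite measure on $S^n$. Write $|\nu|$ for its mass
and $\beta(\nu)$ for the mass of its largest atom, with $\beta(\nu)=0$
if there are no atoms. We study
\begin{equation}\label{eq}
 Pu+(n-1)!=(n-1)!\,\big(e^{nu}+\tfrac12\nu\big).
\end{equation}
A solution is a function $u\in L^1$ with $e^{nu}\in L^1$ that satisfies
\eqref{eq} as a distribution. We put
\[
 m=e^{nu}\sigma,\qquad \omega=m+\tfrac12\nu,\qquad \rho=1-\tfrac12|\nu| .
\]
Integration of \eqref{eq} shows that $\omega$ is a probability measure.
Hence the volume of $g$ is $\rho|S^n|$, and $|\nu|<2$ is necessary.

There are two main examples. A smooth conformal metric with
$Q_g\ge(n-1)!$ solves \eqref{eq} with $\nu=2(Q_g/(n-1)!-1)m$. Next, let
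$q_1,\ldots,q_N$ be distinct points, $-1<\gamma_j<0$, and
$\nu=\sum_j|\gamma_j|\delta_{q_j}$. A solution is then smooth away from
the $q_j$ and has $Q_g=(n-1)!$ there, and
$u-\gamma_j\log|x-q_j|$ is continuous at $q_j$. We call it a
\emph{conic metric with $Q=(n-1)!$ and orders $\gamma_j$}.

\subsection{Existence and uniqueness}
Call $\nu$ a \emph{balanced pair} if $\nu=\beta(\delta_p+\delta_q)$
with $p\ne q$ and $\beta>0$.

\begin{theorem}[Uniformization]\label{main}
Let $n\ge3$, and let $\nu\ge0$ satisfy $0<|\nu|<2$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
\item If $\beta(\nu)<|\nu|/2$, then \eqref{eq} has exactly one solution.
Its linearization is invertible.
\item If $\nu$ is a balanced pair, the solutions form a single orbit of
the one-parameter group of dilations fixing $p$ and $q$. For antipodal
$p,q$ they are rotationally symmetric.
\item In every other case \eqref{eq} has no solution.
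\end{enumerate}
\end{theorem}

\begin{corollary}[Conic spheres]\label{conic}
Let $N\ge1$ and $-1<\gamma_j<0$. A conic metric on $S^n$ with
$Q=(n-1)!$ and orders $\gamma_j$ at $q_j$ exists if and only if
\begin{equation}\label{troyanov}
 0<2+\sum_{j=1}^N\gamma_j<2\min_j(1+\gamma_j),
\end{equation}
or $N=2$ and $\gamma_1=\gamma_2$. It is unique in the first case, and
unique up to dilations in the second.
\end{corollary}

The corollary is Theorem~\ref{main} for atomic $\nu$. The criterion
depends neither on the dimension nor on the positions of the points.
Under \eqref{troyanov}, uniqueness shows that every M\"obius map
preserving the weighted points is an isometry.

\subsection{The spectral gap and the sharp exponential inequality}
In the next two statements $u$ is any solution of \eqref{eq}, and
$\nu=0$ is allowed. Write $\bar f=\rho^{-1}\int f\,dm$.

\begin{theorem}[Lichnerowicz estimate]\label{gap}
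Every $f\in H^{n/2}(S^n)$ satisfies
\begin{equation}\label{gapineq}
 \int fPf\,d\sigma\ge n!\int(f-\bar f)^2\,dm .
\end{equation}
Equality holds for some nonconstant $f$ if and only if $\nu=0$ or $\nu$
is a balanced pair. In particular, every smooth conformal metric on
$S^n$ with $Q_g>0$ has
\[
 \lambda_1(P_g)\ge n\min Q_g ,
\]
with equality exactly when $Q_g$ is constant.
\end{theorem}

\begin{theorem}[Beckner inequality under a curvature bound]\label{onofri}
Every $f\in H^{n/2}(S^n)$ satisfies
\begin{equation}\label{onofriineq}
 \log\Big(\frac1\rho\int e^{n(f-\bar f)}\,dm\Big)
 \le\frac{n}{2(n-1)!\,\rho}\int fPf\,d\sigma .
\end{equation}
Unless $\nu=0$ or $\nu$ is a balanced pair, equality holds only for
constants.
\end{theorem}

For smooth $g$, \eqref{onofriineq} is Beckner's inequality with all
averages taken for $g$ and with the constant of the round sphere.

Everything rests on Proposition~\ref{key}. It bounds the Green energy
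of $\Delta_g\varphi$ for the operator $P_g$ by the integral of
$Q_g^{-1}\Ric_g(\nabla\varphi,\nabla\varphi)$. The Bochner formula for
the second-order Laplacian then gives the sharp bound for the operator
of order $n$.

\subsection{Relation to earlier work}
On $S^2$, Troyanov \cite{Troyanov} proved existence under
\eqref{troyanov}. Luo and Tian \cite{LT} proved necessity and
uniqueness for $N\ge3$. Their proof uses spherical convex polytopes and
is specific to surfaces.

In dimension four, Fang and Ma \cite{FM} proved existence in the
subcritical case and treated spheres with two cone points. Entire
solutions with one finite singularity, which correspond to two cones,
were studied by Hyder, Mancini and Martinazzi \cite{HMM} and by
Ahmedou, Wu and Zhang \cite{JFA}. Their nondegeneracy in dimension four
is part of \cite{AWZBlowup}. Thus the existence assertions of
Corollary~\ref{conic} are known or follow from standard arguments, and
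we prove them only for completeness. For $\nu=0$ the solutions are the
round metrics \cite{CY,Lin,WX}. V\'etois \cite{Vetois} proved
uniqueness in the conformal class of a closed Einstein manifold with
positive scalar curvature other than the sphere. To our knowledge,
neither uniqueness nor the necessity of \eqref{troyanov} was known for
general configurations of three or more cones in any dimension
$n\ge3$. We know of no earlier form of Theorems~\ref{gap} and
\ref{onofri} for $n\ge3$ beyond the round and two-cone cases.

Several ideas are borrowed. Li, Wei and Xu \cite{LWX} showed that
nonnegative top-order $Q$-curvature leads to nonnegative Ricci
curvature for conformal metrics on $\R^n$, and \eqref{ricci} is a
formula of that kind. The passage from an eigenvalue bound to
uniqueness by backward continuation is that of Aubin \cite{Aubin} and
Bando and Mabuchi \cite{BM} for K\"ahler--Einstein metrics.
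Theorem~\ref{onofri} is an analogue of the inequality of Ding and Tian
\cite{DT}. Gursky and Streets \cite{GS} used a Ricci-weighted
Poincar\'e inequality for the uniqueness problem for $\sigma_2$. The
new ingredient here is the two-point identity of
Lemma~\ref{identity}, with its consequence Proposition~\ref{key}. We
make no claim for positive orders or for other conformal classes.

\smallskip
\noindent\textit{Use of artificial intelligence.}
This paper was written by an AI system.

\section{Variational setting}
\subsection{Potentials and regularity}
We use two published facts \cite{Beckner,Branson}. The first is the
Green formula. For a finite measure $\eta$ put
\[
 \G\eta(x)=\int\big(c_n-2\log|x-y|\big)\,d\eta(y),
\]
where $|x-y|$ is the chordal distance and $c_n$ is chosen so that
$\G\sigma=0$. Then
\begin{equation}\label{green}
 P\G\eta=(n-1)!\,\big(\eta-\eta(S^n)\sigma\big).
\end{equation}
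For $s>1$ the operator $\G$ is bounded from $L^s$ to $C(S^n)$ and to
$H^{n/2}$. The second fact is Beckner's inequality. On
$\cH=\{v\in H^{n/2}:\int v\,d\sigma=0\}$,
\begin{equation}\label{beckner}
 \log\int e^{nv}\,d\sigma\le A(v),\qquad
 A(v)=\frac{n}{2(n-1)!}\int vPv\,d\sigma .
\end{equation}
Equality holds when $v$ differs by a constant from $\log|\phi'|$ for a
M\"obius map $\phi$.

Equation \eqref{eq} is M\"obius covariant. Indeed
$P(f\circ\phi)=\phi^*(Pf)$ as measures, and
$u\circ\phi+\log|\phi'|$ solves \eqref{eq} with $m,\nu$ replaced by
$\phi^*m,\phi^*\nu$.

\begin{lemma}\label{reg}
For a finite measure $\eta\ge0$, the function $\exp(\frac n2\G\eta)$ is
bounded below by a positive constant and lies in $L^s$ whenever $s\ge1$
and $s\beta(\eta)<1$. If $u$ solves \eqref{eq}, then $\beta(\nu)<1$,
$u$ is bounded below, and $m\in L^s$ for some $s>1$.
\end{lemma}
\begin{proof}
The kernel of $\G$ is bounded below. Every point is the center of a
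ball $B$ with $b=\eta(B)<1/s$. If $b=0$, the function is bounded on the
ball of half the radius. Otherwise Jensen's inequality bounds it there
by $Cb^{-1}\int_B|x-y|^{-nb}\,d\eta(y)$, which lies in $L^s$.

By \eqref{green} a solution is $\G\omega$ plus a constant. Hence
$e^{nu}\ge c|x-q|^{-n\nu(\{q\})}$ for every $q$, and integrability gives
$\beta(\nu)<1$. Since $m$ has no atoms, $\beta(2\omega)=\beta(\nu)$.
Apply the first assertion to $\eta=2\omega$.
\end{proof}

In particular $u-\frac12\G\nu=\G m+\mathrm{const}$ is continuous.
Elliptic regularity makes $u$ smooth off the support of $\nu$.

\subsection{The functional and its Hessian}
Assume $|\nu|<2$ and $\beta(\nu)<1$. Put $K=\exp(\frac n2\G\nu)$ and,
on $\cH$,
\[
 Z(v)=\int Ke^{nv}\,d\sigma,\qquad
 J_t(v)=A(v)-t\log Z(v),\qquad 0\le t\le\rho .
\]
By \eqref{beckner} and Rellich's theorem, $v\mapsto e^{nv}$ is smooth
and sequentially weak-to-strong continuous from $\cH$ to every $L^p$,
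$p<\infty$. Thus $\log Z$ is smooth, also in $K\in L^s$ with $s>1$. It
is weakly continuous and has compact gradient. It follows that $J_t$ is
weakly lower semicontinuous, and that bounded sets of critical points,
with $t$ varying, are relatively compact.

For $t>0$, a critical point satisfies $v=\G m$ with
$m=tKe^{nv}\sigma/Z(v)$. By Lemma~\ref{reg}, the formula
$u=v+\frac12\G\nu+\frac1n\log(t/Z(v))$ is a bijection from the critical
points of $J_t$ to the solutions of \eqref{eq} with datum
\begin{equation}\label{nut}
 \nu_t=\nu+2(\rho-t)\sigma .
\end{equation}
The Hessian is
\begin{equation}\label{hessian}
 D^2J_t(v)[f,f]=\frac n{(n-1)!}
 \Big(\int fPf\,d\sigma-n!\int(f-\bar f)^2\,dm\Big),
\end{equation}
where $\bar f$ is the $m$-average. It is a compact perturbation of
$D^2A$, and so is invertible when its kernel is trivial.

\section{Green energy and Ricci curvature}
\subsection{A two-point identity in Euclidean space}
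Identify vectors and one-forms on $\R^n$, and normalize the product on
two-forms by $|a\wedge b|^2=|a|^2|b|^2-(a\cdot b)^2$. For $x\ne y$ put
\[
 r=|x-y|,\qquad e=\frac{x-y}r,\qquad \xi_y(x)=\frac er .
\]
Let $R=R_{xy}$ be the reflection in $e^\perp$. It acts isometrically
on two-forms by $RF=F-2e\wedge\iota_eF$.

\begin{lemma}\label{identity}
Let $V$ be a smooth vector field on $\R^n$, $n\ge3$, with
$|V|+(1+|x|)|\nabla V|\le C(1+|x|)^{-n-1}$. Set
\[
 \Theta(x,y)=V(x)\wedge\xi_y(x)-\frac{dV(x)}{2(n-2)} .
\]
Then
\begin{equation}\label{twopoint}
 \iint\langle\Theta(x,y),R\,\Theta(y,x)\rangle\,dx\,dy
 =-\frac{n-1}{2(n-2)}\iint\log r\,\dv V(x)\,\dv V(y)\,dx\,dy .
\end{equation}
\end{lemma}
\begin{proof}
By a cutoff and dominated convergence we may assume that $V$ has
compact support. Write $k=n-2$ and $F=dV$. An unprimed field is
evaluated at $x$ and a primed one at $y$. Define
\[
 E=-\iint\log r\,\dv V\dv V',\qquad
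 B=-\iint\log r\,\langle F,F'\rangle,\qquad
 I=\iint\frac{V\cdot V'}{r^2}.
\]
Since $R(V\wedge e)=-V\wedge e$, we have
$R\,\Theta(y,x)=V'\wedge e/r-RF'/(2k)$. The two mixed terms in
\eqref{twopoint} are exchanged by $x\leftrightarrow y$. The left side
is therefore $T_1-T_2/k+T_3/(4k^2)$, where
\[
 T_1=\iint\frac{\langle V\wedge e,V'\wedge e\rangle}{r^2},\quad
 T_2=\iint\frac{\langle F,V'\wedge e\rangle}{r},\quad
 T_3=\iint\langle F,RF'\rangle .
\]

The Hessian of $\log r$ in $x$ is $r^{-2}(\mathrm{Id}-2e\otimes e)$.
It is locally integrable and has trace $kr^{-2}$. Integrating by parts
once in each variable gives
\[
 E=\iint\frac{V\cdot V'-2(V\cdot e)(V'\cdot e)}{r^2},\qquad B=kI-E .
\]
Hence $T_1=(I+E)/2=((n-1)E+B)/(2k)$.

Next, $\int V'\wedge e/r\,dy=-d(\log|\cdot|*V)=-\log|\cdot|*F$. This
gives $T_2=B$.

Finally, $\int F=0$, so $T_3=-2\iint e_ie_jF_{il}F'_{jl}$, with
summation over all repeated indices. The function
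$\Psi(z)=\frac12|z|^2\log|z|$ satisfies
\[
 e_ie_j=(\partial_i\partial_j\Psi)(x-y)-(\log r+\tfrac12)\delta_{ij},
 \qquad \Delta\Psi=n\log|z|+\mathrm{const}.
\]
As $F_{il}F'_{il}=2\langle F,F'\rangle$, the term with $\delta_{ij}$
contributes $2B$ to $\iint e_ie_jF_{il}F'_{jl}$. Since $F$ is closed,
$d\delta F=-\Delta F$, where $\delta=d^*$. The term with $\Psi$ thus
contributes
\[
 -\int\langle\Psi*\delta F,\delta F\rangle
 =\int\langle(\Delta\Psi)*F,F\rangle=-nB .
\]
Therefore $T_3=2kB$. In the sum $T_1-T_2/k+T_3/(4k^2)$ the coefficient
of $B$ is $\frac1{2k}-\frac1k+\frac1{2k}=0$. What remains is
$(n-1)E/(2k)$.
\end{proof}

\subsection{The estimate for smooth metrics}
Let $g=e^{2u}g_0$ be smooth with $Q_g>0$. Put
$\vartheta=Q_g/(n-1)!$, so that $\omega=\vartheta m$ is a probability
measure and $u=\G\omega+\mathrm{const}$. In stereographic coordinates
the chordal distance is $2|x-y|(1+|x|^2)^{-1/2}(1+|y|^2)^{-1/2}$.
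Consequently $g=e^{2w}|dx|^2$ with
\[
 w(x)=-2\int\log|x-y|\,d\omega(y)+\mathrm{const}.
\]
Writing $\bar\xi(x)=\int\xi_y(x)\,d\omega(y)$, we obtain
\[
 \nabla w=-2\bar\xi,\qquad
 \nabla^2w=-2\int\big(|\xi_y|^2\,\mathrm{Id}-2\xi_y\otimes\xi_y\big)\,d\omega(y).
\]
Insert these in
$\Ric_g=-(n-2)(\nabla^2w-dw\otimes dw)-(\Delta w+(n-2)|dw|^2)\,\mathrm{Id}$.
For a tangent vector $Y$ at $x$ the result is, in Euclidean norms,
\begin{equation}\label{ricci}
\begin{aligned}
 \Ric_g(Y,Y)&=4(n-2)\int|Y\wedge(\xi_y-\bar\xi)|^2\,d\omega(y)\\
 &=2(n-2)\iint|Y\wedge(\xi_y-\xi_z)|^2\,d\omega(y)\,d\omega(z).
\end{aligned}
\end{equation}
In particular $\Ric_g\ge0$. The last expression is monotone in
$\omega$, and $\omega=\sigma$ for $g_0$. Hence, for $c>0$,
\begin{equation}\label{riccilower}
 \omega\ge c\sigma\quad\Longrightarrow\quad \Ric_g\ge c^2(n-1)g_0 .
\end{equation}

\begin{proposition}[Green energy bound]\label{key}
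Let $g$ be a smooth conformal metric on $S^n$ with $Q_g>0$. For
$\varphi\in C^\infty(S^n)$ put $X=\nabla_g\varphi$ and
$f=\Delta_g\varphi$. Then
\begin{equation}\label{keyineq}
 \int f\,\G(fm)\,dm\le\frac1{n-1}\int\vartheta^{-1}\Ric_g(X,X)\,dm .
\end{equation}
If $Q_g\ge(n-1)!$, and $\mathring\nabla^2$ denotes the trace-free
Hessian of $g$, then
\begin{equation}\label{deficit}
 \int f^2\,dm-n\int f\,\G(fm)\,dm
 \ge\frac n{n-1}\int|\mathring\nabla^2\varphi|_g^2\,dm .
\end{equation}
\end{proposition}
\begin{proof}
In the stereographic chart $m=|S^n|^{-1}e^{nw}dx$ and
$X=e^{-2w}\nabla\varphi$. Set
\[
 V=|S^n|^{-1}e^{(n-2)w}\nabla\varphi,\qquad Y=X/\vartheta .
\]
Then $V\,dx=Xm=Y\omega$ and $\dv V\,dx=fm$. Also $V=O(|x|^{2-2n})$ and
$\nabla V=O(|x|^{1-2n})$, so Lemma~\ref{identity} applies. Because $X$
is a gradient,
\[
 dV=(n-2)\,dw\wedge V=2(n-2)\,V\wedge\bar\xi .
\]
Thus $\Theta(x,y)\,dx=\alpha(x,y)\,d\omega(x)$, where
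\[
 \alpha(x,y)=Y(x)\wedge\big(\xi_y(x)-\bar\xi(x)\big).
\]
The measure $fm$ has mass zero, so its logarithmic energy is the same
for the chordal and the Euclidean distance. Apply \eqref{twopoint},
then the Cauchy--Schwarz inequality in $L^2(\omega\otimes\omega)$, and
then \eqref{ricci}:
\begin{align*}
 \frac{n-1}{4(n-2)}\int f\,\G(fm)\,dm
 &=\iint\langle\alpha(x,y),R\,\alpha(y,x)\rangle\,d\omega(x)\,d\omega(y)\\
 &\le\iint|\alpha(x,y)|^2\,d\omega(x)\,d\omega(y)
 =\frac1{4(n-2)}\int\Ric_g(Y,Y)\,d\omega .
\end{align*}
This is \eqref{keyineq}. The integrated Bochner formula reads
\begin{equation}\label{bochner}
 \int\Ric_g(X,X)\,dm+\int|\mathring\nabla^2\varphi|_g^2\,dm
 =\frac{n-1}n\int f^2\,dm .
\end{equation}
When $\vartheta\ge1$, the inequality $\Ric_g\ge0$ lets us drop the
factor $\vartheta^{-1}$ in \eqref{keyineq}. Then \eqref{bochner} gives
\eqref{deficit}.
\end{proof}

\section{The spectral gap for singular metrics}
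\subsection{Smoothing with the curvature bound}
\begin{lemma}\label{smooth}
Let $u$ solve \eqref{eq}. For $0<\varepsilon\le1$ put
$u_\varepsilon=e^{\varepsilon\Delta}u-\varepsilon$, using the heat
semigroup of $g_0$. The metrics $g_\varepsilon=e^{2u_\varepsilon}g_0$
are smooth and have $Q_{g_\varepsilon}>(n-1)!$. The $u_\varepsilon$ are
uniformly bounded below, and $m_\varepsilon=e^{nu_\varepsilon}\sigma$
tends to $m$ in $L^s$ for some $s>1$.
\end{lemma}
\begin{proof}
The semigroup commutes with $P$ and is given by a smooth positive
probability kernel. By Jensen's inequality,
\[
 \frac{Pu_\varepsilon+(n-1)!}{(n-1)!}=e^{\varepsilon\Delta}\omega
 \ge e^{\varepsilon\Delta}m>e^{nu_\varepsilon}.
\]
The lower bound comes from Lemma~\ref{reg}. Since $u_\varepsilon\to u$
in measure and the majorants $e^{\varepsilon\Delta}m$ converge in
$L^s$, so do the $m_\varepsilon$.
\end{proof}

\subsection{The first eigenvalue and the case of equality}
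Since $m\in L^s$, the embedding of $H^{n/2}$ in $L^2(m)$ is compact.
Let $\lambda$ be the first positive eigenvalue of $Pf=\lambda fm$. It
is the best constant in \eqref{gapineq}.

\begin{proposition}\label{rigid}
For every solution of \eqref{eq}, $\lambda\ge n!$. If $\lambda=n!$,
then $\nu$ is supported on at most two points. In that case each first
eigenfunction satisfies $fm=\dv(Wm)$ for a conformal Killing field $W$
whose flow preserves $\nu$.
\end{proposition}
\begin{proof}
\emph{The lower bound.}
Let $f\ne0$ be a first eigenfunction. Then $\int f\,dm=0$, and $f$
differs by a constant from $\frac{\lambda}{(n-1)!}\G(fm)$. As $f$ lies
in every $L^p$, it is continuous. Moreover
\[
 \int f\,\G(fm)\,dm=\frac{(n-1)!}\lambda\int f^2\,dm .
\]
Choose smooth $f_\varepsilon\to f$ uniformly with
$\int f_\varepsilon\,dm_\varepsilon=0$. Solve
$\Delta_{g_\varepsilon}\varphi_\varepsilon=f_\varepsilon$ and put
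$X_\varepsilon=\nabla_{g_\varepsilon}\varphi_\varepsilon$. Since
$f_\varepsilon m_\varepsilon\to fm$ in $L^s$, \eqref{deficit} gives
\begin{equation}\label{limitdeficit}
 \Big(1-\frac{n!}\lambda\Big)\int f^2\,dm\ge\frac n{n-1}
 \limsup_{\varepsilon\to0}
 \int|\mathring\nabla^2\varphi_\varepsilon|^2_{g_\varepsilon}\,dm_\varepsilon .
\end{equation}
Hence $\lambda\ge n!$. From now on suppose $\lambda=n!$.

\smallskip\emph{The limiting field.}
Let $SX$ be the trace-free part of $\frac12\mathcal L_Xg_0$. Conformal
covariance gives
$|\mathring\nabla^2\varphi_\varepsilon|_{g_\varepsilon}=|SX_\varepsilon|_{g_0}$.
We have $m_\varepsilon\ge c\sigma$ uniformly, so \eqref{limitdeficit}
implies $SX_\varepsilon\to0$ in $L^2(\sigma)$. The curvature measure of
$g_\varepsilon$ is at least $m_\varepsilon$. Thus \eqref{riccilower}
and \eqref{bochner} yield
\begin{equation}\label{Xbound}
 \int|X_\varepsilon|_{g_0}^2\,dm_\varepsilon\le C .
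\end{equation}
The operator $S$ has injective symbol, and its kernel is the
finite-dimensional space of conformal Killing fields. By the elliptic
estimate for $S$, a subsequence of $X_\varepsilon$ converges in
$L^2(\sigma)$ to such a field $W$.

By \eqref{Xbound},
$\int_U|X_\varepsilon|_{g_0}\,dm_\varepsilon\le Cm_\varepsilon(U)^{1/2}$
for every Borel set $U$. Also
$e^{2u_\varepsilon}\le Ce^{nu_\varepsilon}$. Vitali's theorem gives
\begin{equation}\label{vitali}
 e^{nu_\varepsilon}X_\varepsilon\to e^{nu}W,\qquad
 e^{2u_\varepsilon}X_\varepsilon\to e^{2u}W\qquad\text{in }L^1(\sigma).
\end{equation}
Passing to the limit in
$\dv(X_\varepsilon m_\varepsilon)=f_\varepsilon m_\varepsilon$, we get
$\dv(Wm)=fm$. In particular $W\ne0$.

\smallskip\emph{Invariance of $\nu$.}
Let $\phi_\tau$ be the flow of $W$. The last identity gives
\[
 \phi_\tau^*m-m=\int_0^\tau\phi_\theta^*(fm)\,d\theta
 =\int_0^\tau(f\circ\phi_\theta)\,\phi_\theta^*m\,d\theta .
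\]
This is a linear equation in $L^1$ with bounded coefficient. Its unique
solution is
$\phi_\tau^*m=\exp(\int_0^\tau f\circ\phi_\theta\,d\theta)\,m$. The
conformal factor of $\phi_\tau^*g$ is therefore
$u+\frac1n\int_0^\tau f\circ\phi_\theta\,d\theta$. Apply $P$ to it, and
use M\"obius covariance and $Pf=n!\,fm$. We find
\[
 \phi_\tau^*\omega=\omega+\int_0^\tau\phi_\theta^*(fm)\,d\theta
 =\omega+\phi_\tau^*m-m .
\]
Hence $\phi_\tau^*\nu=\nu$.

\smallskip\emph{The support.}
Suppose that $\{\phi_\tau\}$ is relatively compact in the M\"obius
group. Averaging $\sigma$ over its closure gives a smooth positive
invariant measure $\tilde\sigma$. By \eqref{vitali},
\[
 0=\int d\varphi_\varepsilon(W)\,d\tilde\sigma
 =\int e^{2u_\varepsilon}g_0(X_\varepsilon,W)\,d\tilde\sigma
 \longrightarrow\int e^{2u}|W|_{g_0}^2\,d\tilde\sigma>0 ,
\]
a contradiction. The flow is therefore parabolic or loxodromic. It has
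at most two fixed points, and every orbit tends to one of them. By
Poincar\'e recurrence the finite invariant measure $\nu$ is supported
on the fixed points.
\end{proof}

\section{Continuation in the mass and the sharp inequality}
\subsection{Backward continuation}
\begin{proposition}\label{unique}
If the support of $\nu$ has at least three points, then \eqref{eq} has
at most one solution, and $D^2J_\rho$ is positive definite at it.
\end{proposition}
\begin{proof}
We may assume that a solution exists, so that the $J_t$ are defined.
For $0<t\le\rho$ the support of the measure \eqref{nut} has at least
three points. By Proposition~\ref{rigid} and \eqref{hessian}, the
Hessian is positive definite and invertible at every critical point of
$J_t$. The same is true of $J_0=A$.

A critical point $v_\rho$ thus continues to a smooth branch $v_t$ for
$t$ below $\rho$. Differentiating $DA(v_t)=t\,D\log Z(v_t)$ gives
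$D^2J_t(v_t)\dot v_t=D\log Z(v_t)$. Hence
\[
 \frac d{dt}A(v_t)=t\,D\log Z(v_t)[\dot v_t]
 =t\,D^2J_t(v_t)[\dot v_t,\dot v_t]\ge0 .
\]
The branch stays bounded as $t$ decreases. By compactness of bounded
sets of critical points and the implicit function theorem, it extends
to $[0,\rho]$. Necessarily $v_0=0$. The set of $t$ where two such
branches agree is closed, is open by the implicit function theorem, and
contains $0$. So they agree at $t=\rho$.
\end{proof}

\subsection{Every solution is a minimizer}
\begin{proposition}\label{minimizer}
Every solution of \eqref{eq} satisfies \eqref{onofriineq}.
Equivalently, every critical point of $J_\rho$ is a global minimizer.
\end{proposition}
\begin{proof}
Let $v=\G m$ be the critical point. For $f\in\cH$, \eqref{green} gives
$A(v+f)=A(v)+A(f)+n\int f\,dm$. Therefore
\begin{equation}\label{difference}
 J_\rho(v+f)-J_\rho(v)
 =A(f)-\rho\log\Big(\frac1\rho\int e^{n(f-\bar f)}\,dm\Big).
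\end{equation}
Both sides of \eqref{onofriineq} are unchanged when a constant is added
to $f$. This proves the equivalence.

Suppose first that $g$ is smooth with $Q_g>(n-1)!$. Then $\nu$ is
smooth and positive, $K$ is bounded, and $\rho<1$. By \eqref{beckner},
$J_\rho$ is coercive and has a minimizer. By Proposition~\ref{unique}
the minimizer is $v$.

In general, apply this case to the metrics of Lemma~\ref{smooth}. For
smooth $f$, inequality \eqref{onofriineq} passes to the limit because
$m_\varepsilon\to m$ in $L^s$. It extends to $H^{n/2}$ by density.
\end{proof}

\section{Classification of the solvable data}
Write $\beta=\beta(\nu)$. The inequality $\beta<|\nu|/2$ is equivalent
to $\rho<1-\beta$, and likewise for equality and for the reverse
inequality.

\subsection{Existence and nonexistence}
\begin{proof}[Proof of Theorem~\ref{main}(i)]
Since $\rho<1-\beta$, we can choose $s>1$ with $s\beta<1$ and
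$\rho s'<1$, where $s'=s/(s-1)$. By Lemma~\ref{reg}, H\"older's
inequality and \eqref{beckner},
\[
 \log Z(v)\le\log\|K\|_{L^s}+\frac1{s'}\log\int e^{ns'v}\,d\sigma
 \le C+s'A(v).
\]
Thus $J_\rho$ is coercive and has a minimizer. The support of $\nu$ has
at least three points, because $\beta<|\nu|/2$.
Proposition~\ref{unique} gives uniqueness and shows that
\eqref{hessian} is positive definite. The linearization of \eqref{eq}
is $P-n!\,m$. It takes the value $-n!\rho$ as a form on the constant
$1$, which is orthogonal for this form to the functions of $m$-average
zero. On those functions it is a positive multiple of \eqref{hessian}.
So it is invertible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(iii)]
Suppose a solution exists. Then $\beta<1$, and $J_\rho$ is bounded
below by Proposition~\ref{minimizer}. Let $q$ carry an atom of mass
$\beta$, and take stereographic coordinates centered at $q$. The
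functions
\[
 f_L=\log\frac{L(1+|x|^2)}{1+L^2|x|^2},\qquad L\to\infty,
\]
are logarithmic conformal factors of M\"obius maps. They satisfy
$\int e^{nf_L}d\sigma=1$ and $\int f_L\,d\sigma=-\log L+O(1)$. Put
$v_L=f_L-\int f_L\,d\sigma$. The equality case of \eqref{beckner} gives
$A(v_L)=n\log L+O(1)$. On $\{|x|<1/L\}$ we have $v_L=2\log L+O(1)$ and
$K\ge cL^{n\beta}$. Hence $Z(\rho v_L)\ge cL^{n(2\rho+\beta-1)}$, and
\[
 J_\rho(\rho v_L)\le n\rho(1-\beta-\rho)\log L+O(1).
\]
It follows that $\rho\le1-\beta$. There is thus no solution when
$\beta>|\nu|/2$.

Now let $\beta=|\nu|/2$, with $\nu$ not a balanced pair. The support of
$\nu$ has at least three points, so the solution is a nondegenerate
critical point by Proposition~\ref{unique}. Replace $\nu$ by
$\nu+\varepsilon\delta_q$. This changes $\rho$ to $\rho-\varepsilon/2$,
and the new weight tends to $K$ in some $L^s$, $s>1$, by dominated
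convergence. The implicit function theorem gives a solution for small
$\varepsilon>0$. But $\beta+\varepsilon>(|\nu|+\varepsilon)/2$, which
contradicts the preceding paragraph.
\end{proof}

\subsection{Balanced pairs}
\begin{proof}[Proof of Theorem~\ref{main}(ii)]
By M\"obius covariance we may take $p,q$ antipodal. Here
$\rho=1-\beta$. For $0<t<\rho$, part (i) applies to $\nu_t$. Thus $J_t$
has a unique critical point $v_t$. By uniqueness it is invariant under
all isometries preserving $\{p,q\}$.

\smallskip\emph{A limiting solution.}
Let $\rho/2\le t<\rho$ and let $m_t$ be the corresponding volume
measure. Take stereographic coordinates with $p=0$ and $q=\infty$, put
$\tau=\log|x|$, and write the metric as
$e^{2\psi(\tau)}(d\tau^2+g_{S^{n-1}})$. The measure
$\omega'=m_t+(\rho-t)\sigma$ has mass $\rho$ and is even in $\tau$.
The Green representation gives
\[
 \psi=(1-\beta)\tau-2\int\log|x-y|\,d\omega'(y)+\mathrm{const}.
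\]
The mean of $2\log|x-y|$ over $|y|=e^{\tau'}$ is
$\tau+\tau'+|\tau-\tau'|+O(1)$, uniformly. Since $\rho=1-\beta$,
\[
 \psi=-U+O(1),\qquad U(\tau)=\int|\tau-\tau'|\,d\omega'+c_t ,
\]
for a suitable constant $c_t$, with an error bounded independently of
$t$. So the density of $m_t$ with respect to $d\tau$ is comparable to
$e^{-nU}$.

Put $M(\tau)=m_t(\{|\tau'|<\tau\})$ for $\tau>0$. The function $U$ is
even and convex, and $M\le U'\le1$ on $(0,\infty)$. Consequently
\[
 t\ge c\int_0^\infty e^{-nU}d\tau\ge c'e^{-nU(0)},\qquad
 \frac{t^2}2=\int_0^\infty M\,dM
 \le C\int_0^\infty U'e^{-nU}d\tau\le C'e^{-nU(0)} .
\]
Thus $U(0)$ is bounded. It follows that $M(1)\ge c$, and then that
$U(\tau)\ge c|\tau|-C$. The density of $m_t$ with respect to $\sigma$
is therefore at most $C\operatorname{dist}(\cdot,\{p,q\})^{c-n}$ for a
fixed $c>0$. This lies in some $L^s$, $s>1$. Hence $v_t=\G m_t$ is
bounded in $\cH$. Along a sequence $t\uparrow\rho$ it converges to a
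rotationally symmetric critical point $v_*$ of $J_\rho$.

\smallskip\emph{The orbits are open.}
Let $\cM$ be the critical set of $J_\rho$. By
Proposition~\ref{minimizer} it is the set of global minimizers. The
group $\Gamma=\R\times SO(n)$ of dilations and rotations fixing $p,q$
acts continuously on $\cM$, through its action on $m\in L^s$.

Fix $v\in\cM$, with measure $m$ and stabilizer $\Gamma_m$. By
Proposition~\ref{rigid}, each $f$ in the kernel of $D^2J_\rho(v)$
satisfies $(f-\bar f)m=\dv(Wm)$ for some $W$ in the Lie algebra of
$\Gamma$. The map $W\mapsto\dv(Wm)$ vanishes on the Lie algebra of
$\Gamma_m$. So the kernel has dimension $d\le\dim\Gamma/\Gamma_m$. By
Lyapunov--Schmidt reduction, $\cM$ lies near $v$ in a manifold of
dimension $d$. The orbit map sends a neighborhood in $\Gamma/\Gamma_m$
continuously and injectively into this manifold. By invariance of
domain the dimensions agree and the image is open. Every orbit is
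therefore open in $\cM$, and hence also closed.

\smallskip\emph{There is only one orbit.}
Let $O$ be an orbit. Closed bounded subsets of $\cM$ are compact, so
$A$ attains its minimum $a$ on $O$, on a compact set $O_a$. The set
$(\cM\setminus O)\cap\{A\le a\}$ is also compact. Choose $\delta>0$ so
that it is disjoint from the weakly closed set
\[
 \mathcal N=\{v\in\cH:\operatorname{dist}_{L^2}(v,O_a)\le\delta\}.
\]
For $0<t<\rho$ the functional
$J_t=\frac t\rho J_\rho+(1-\frac t\rho)A$ is coercive. Let $w_t$
minimize it on $\mathcal N$. Comparison with a point of $O_a$ gives
\[
 A(w_t)\le a,\qquad
 J_\rho(w_t)\le\min J_\rho+\Big(\frac\rho t-1\Big)a .
\]
As $t\uparrow\rho$, every weak limit point of $w_t$ lies in
$\cM\cap\{A\le a\}\cap\mathcal N=O_a$. Weak convergence in $\cH$
implies convergence in $L^2$, so $w_t$ is interior to $\mathcal N$ for
$t$ near $\rho$. It is then a critical point of $J_t$, and $w_t=v_t$.
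Thus $v_*\in O$. Since $O$ was arbitrary, $\cM$ is the orbit of $v_*$.
Rotations fix $v_*$, so this orbit consists of its dilates.
\end{proof}

\subsection{The equality statements}
\begin{proof}[Proof of Theorems~\ref{gap} and~\ref{onofri}]
The inequalities are Propositions~\ref{rigid} and~\ref{minimizer}.
Suppose that equality holds in \eqref{gapineq} for a nonconstant $f$.
Then $\nu$ is supported on at most two points. By
Theorem~\ref{main}(iii), it is zero or a balanced pair.

Conversely, in these two cases a group of dilations acts on the
solutions. It fixes none of them, since no nonzero finite absolutely
continuous measure is dilation invariant. The critical point is thus
not isolated. Its Hessian \eqref{hessian} has a kernel, and equality
holds in \eqref{gapineq} on that kernel. For a smooth metric, rescale
so that $\min Q_g=(n-1)!$. Then $\nu$ has no atoms, and it vanishes
exactly when $Q_g$ is constant.

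Finally, if equality holds in \eqref{onofriineq} for $f\in\cH$, then
$v+f$ minimizes $J_\rho$ by \eqref{difference}. Outside the two
exceptional cases, Theorem~\ref{main} gives $f=0$.
\end{proof}

\section{Volume comparison and the singular Paneitz equation}
\subsection{A comparison of Bishop type}
A smooth metric $e^{2w}|dx|^2$ on $\R^n$ is \emph{normal}, with
$Q$-curvature $Q$, if $Qe^{nw}$ is integrable and
\[
 w(x)=\frac2{(n-1)!\,|S^n|}\int\log\frac{1+|y|}{|x-y|}\,Qe^{nw}\,dy
 +\mathrm{const}.
\]
Put $\Lambda=2\big((n-1)!\,|S^n|\big)^{-1}\int Qe^{nw}dy$. Volume
comparisons for normal metrics were studied by Li and Wei \cite{LW}.
The following bound requires no symmetry.

\begin{corollary}\label{bishop}
If $u$ solves \eqref{eq}, then
$\operatorname{Vol}(g)\le(1-\beta(\nu))|S^n|$. Equality holds exactly
when $\nu=0$ or $\nu$ is a balanced pair. A smooth normal metric on
$\R^n$ with $Q\ge(n-1)!$ and $\Lambda\le2$ satisfies
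\[
 \operatorname{Vol}\le(\Lambda-1)\,|S^n| ,
\]
with equality only if $Q\equiv(n-1)!$ and $\Lambda=2$.
\end{corollary}
\begin{proof}
The first assertion is the inequality $\rho\le1-\beta(\nu)$ of
Theorem~\ref{main}, with its case of equality. For the second,
transport the metric to $S^n$. The integral representation shows that
it solves \eqref{eq} with
\[
 \nu=2\big(Q/(n-1)!-1\big)m+(2-\Lambda)\delta_\infty\ge0 .
\]
Here $\beta(\nu)=2-\Lambda$. This measure has at most one atom, so it
is not a balanced pair.
\end{proof}

\subsection{The round four-sphere at and beyond the first wall}
On the round $S^4$ the equation of \cite{AWZMorse} is
\begin{equation}\label{paneitz}
 Pv=2\kappa\Big(\frac{K_De^{4v}}{\int K_De^{4v}\,dV_{g_0}}
 -\frac1{|S^4|}\Big),\qquad
 K_D=h\prod_{j=1}^N|x-q_j|^{4\gamma_j},
\end{equation}
for $v$ of mean zero. Here $h$ is smooth and positive, $N\ge1$, and
$-1<\gamma_j<0$. The geometric mass is
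$\kappa_D=8\pi^2+4\pi^2\sum_j\gamma_j$, and the first wall is
$\kappa_1=8\pi^2\min_j(1+\gamma_j)$.

\begin{corollary}\label{wall}
Let $\kappa>0$, and suppose that
\begin{equation}\label{hcond}
 P\log h\ge\frac3{\pi^2}(\kappa-\kappa_D)\qquad\text{on }S^4 .
\end{equation}
If $\kappa<\kappa_1$, then \eqref{paneitz} has exactly one solution,
and it is a nondegenerate global minimizer. If $\kappa\ge\kappa_1$,
there is no solution, except when $N=2$, $\gamma_1=\gamma_2$,
$\kappa=\kappa_D$ and $h$ is constant. In that case the solutions form
one orbit of dilations.
\end{corollary}
\begin{proof}
Put $\rho=\kappa/(8\pi^2)$ and
\[
 \nu=\sum_j|\gamma_j|\delta_{q_j}
 +\Big(\frac1{12}P\log h+\frac{\kappa_D-\kappa}{4\pi^2}\Big)\sigma .
\]
Condition \eqref{hcond} says that $\nu\ge0$. We have
$|\nu|=2(1-\rho)$, and by \eqref{green} $K_D$ is a constant multiple of
$\exp(2\G\nu)$. Since $|S^4|=8\pi^2/3$, \eqref{paneitz} is the Euler
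equation of $J_\rho$. The condition $\rho<1-\beta(\nu)$ is
$\kappa<\kappa_1$. The measure $\nu$ is a balanced pair only if its
smooth part vanishes. Integrating that part gives $\kappa=\kappa_D$,
and then $h$ is constant. Apply Theorem~\ref{main} and
Proposition~\ref{minimizer}.
\end{proof}

For constant $h$, condition \eqref{hcond} holds for every
$\kappa\le\kappa_D$. Suppose that $\kappa_1<\kappa_D$. The chamber
formula of \cite{AWZBlowup} then gives degree zero for
$\kappa_1<\kappa\le\kappa_D$. Corollary~\ref{wall} shows that the
solution set is empty on this whole interval and at the resonant mass
$\kappa_1$. No nondegeneracy assumption on the wall data is needed.

\end{document}
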